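\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\DD}{{\mathfrak D}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\aV}[1]{\left\Vert #1\right\Vert}

\begin{document}
\title[Intrinsic metrics and Poisson boundaries]{Intrinsic metrics and Poisson boundaries of (roughly) homogeneous graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

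\begin{abstract}
We show that a Cayley graph with one non-constant harmonic function of finite energy has an intrinsic metric whose boundary is the full Poisson boundary. No local finiteness, moment or entropy condition is needed. The same holds for unimodular random graphs of finite expected degree and for all graphs of bounded local geometry that are roughly isometric to a Cayley graph. In particular, every finitely generated group with positive first $\ell^2$-Betti number has one compact boundary which is the Poisson boundary of all such graphs in its rough isometry class. We also show that all asymptotic cones of these groups have cut points.
\end{abstract}

\maketitle

\section{Introduction}

Two classes of harmonic functions are central to the potential theory of infinite graphs. Those of finite energy are accessible to Hilbert space methods. The existence of non-constant ones is stable under rough isometries \cite{Soa}, and on a Cayley graph it is equivalent to positivity of the first $\ell^2$-Betti number \cite{BV}. Bounded harmonic functions describe the entire asymptotic behavior of the random walk and are represented on the {\em Poisson boundary}. They are much harder to control, and not even their existence is stable under rough isometries \cite{Lyo}.

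Benjamini and Schramm \cite{BS} used a metric boundary to construct non-constant harmonic functions of finite energy on transient planar graphs of bounded valence. Lenz, Puchert and Schmidt \cite{LPS} turned this into a general method based on intrinsic metrics. They note that their theory does not reach the descriptions of {\em all} bounded harmonic functions that are known in the planar case, see \cite{ABGN,AHNR,Geo,HP}. This raises the question of when the boundary of an intrinsic metric is the whole Poisson boundary. Beyond planar graphs, most identifications of Poisson boundaries rest on hyperbolicity \cite{Anc} or on the entropy method of Kaimanovich \cite{Kai}, see e.g. \cite{Kar,MT,CFFT}. The latter requires an invariant walk of finite entropy and a geometric candidate for the boundary.

Our main result answers this question for homogeneous graphs by the following dichotomy. {\em Either all harmonic functions of finite energy are constant, or the Poisson boundary is the boundary of an intrinsic metric with respect to a finite measure.} In the second case every bounded harmonic function is a pointwise limit of uniformly bounded harmonic functions of finite energy. We prove this for every symmetric irreducible random walk on a countable group and, more generally, for unimodular random graphs of finite expected degree, see Theorem~\ref{thm:unimodular}. On a group the translates of a single function suffice to build the boundary, see Theorem~\ref{thm:cayley}.

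We then give up symmetry. The dichotomy persists for every graph of bounded local geometry that is roughly isometric to a Cayley graph, see Corollary~\ref{cor:dichotomy}. In fact, one and the same compact space is the Poisson boundary throughout the rough isometry class. This holds for every finitely generated non-amenable group with non-trivial first $\ell^p$-cohomology for some $p<\infty$, and it includes non-reversible chains, see Theorem~\ref{thm:rough}. The closest earlier result is due to Gournay \cite{Gou}, who showed that $\ell^p$-cohomology gives a non-trivial part of the Poisson boundary which survives rough isometries. We show that for these groups this part generates everything. The examples include torsion groups, to which methods based on hyperbolic actions do not apply.

The estimates behind this stability also restrict the geometry of the graph. They imply that all asymptotic cones of a group with positive first $\ell^2$-Betti number have cut points, see Corollary~\ref{cor:cut}.

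All of these results come from one phenomenon. A path along which a function of finite energy changes substantially is likely to pass through the region where the energy is concentrated. On a homogeneous graph such bottlenecks occur everywhere. They force two walks with the same limit to come close to each other infinitely often, and then Harnack's inequality shows that no bounded harmonic function can tell the two walks apart.

\section{Preliminaries}
This section fixes notation and collects the elementary facts on boundaries that we need. Our conventions on graphs are those of \cite{KLW,LPS}.

\subsection{Graphs and energy}
A {\em graph} $G=(X,b)$ is a countably infinite set $X$ together with a symmetric function $b\colon X\times X\to[0,\infty)$ that vanishes on the diagonal and satisfies $\deg(x):=\sum_y b(x,y)<\infty$. We write $x\sim y$ if $b(x,y)>0$. \textbf{All graphs are assumed to be connected.} The combinatorial metric is denoted by $d$ and its closed balls by $B_r(x)$. We say that $G$ has {\em bounded local geometry} if the number of neighbors of a vertex is bounded and the non-zero values of $b$ are bounded away from $0$ and $\infty$.

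For $1<p<\infty$ and $f\colon X\to\R$ we let
$$Q_p(f):=\frac12\sum_{x,y\in X}b(x,y)|f(x)-f(y)|^p,\qquad \DD^p(G):=\{f\mid Q_p(f)<\infty\}.$$
For $p=2$ we omit the index and speak of {\em functions of finite energy}. Modulo constants, $\DD(G)$ is a Hilbert space with inner product $Q(\cdot,\cdot)$, on which the functionals $f\mapsto f(x)-f(y)$ are continuous. The norm $\aV{\cdot}_p$ refers to the counting measure.

We call $G$ a {\em weighted Cayley graph} if $X$ is a group $\Gamma$ and $b$ is invariant under left multiplication. Such a graph need not be locally finite. A {\em Cayley graph} is the special case given by a finite symmetric generating set with unit weights.

A map $\phi\colon X\to X'$ between two graphs is a {\em rough isometry} if for some $C\geq1$ every point of $X'$ is within distance $C$ of $\phi(X)$ and
$$C^{-1}d(x,y)-C\leq d'(\phi(x),\phi(y))\leq Cd(x,y)+C,\qquad x,y\in X.$$
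A graph of bounded local geometry is {\em non-amenable} if there is $C>0$ with
\begin{equation}\label{eq:sobolev}
\aV{u}_p^p\leq C\,Q_p(u)\quad\text{for all finitely supported }u.
\end{equation}
This is equivalent to the strong isoperimetric inequality. In particular, it is independent of $p$ and invariant under rough isometries, and for Cayley graphs it means that the group is non-amenable, see \cite[Sections~4, 10 and 12]{Woe}.

\subsection{Metric boundaries}
Let $\FF$ be a countable family of bounded functions in $\DD^p(G)$. We enumerate the members of $\FF$ together with the indicator functions of all vertices as $f_1,f_2,\ldots$ and choose $c_i>0$ with $\sum_i c_i(\aV{f_i}_\infty+Q_p(f_i)^{1/p})<\infty$. Then
$$\sigma(x,y):=\sum_i c_i|f_i(x)-f_i(y)|$$
is a totally bounded metric that induces the discrete topology. By Minkowski's inequality $\sum_{x,y}b(x,y)\sigma(x,y)^p<\infty$. For $p=2$ this says precisely that $\sigma$ is {\em intrinsic with respect to a finite measure} in the sense of \cite{LPS}.

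We denote the compact completion of $(X,\sigma)$ by $\overline X^\FF$ and put $\partial_\FF X:=\overline X^\FF\setminus X$. A sequence in $X$ converges to a boundary point if and only if it leaves every finite set and all $f\in\FF$ converge along it. The continuous extensions of the members of $\FF$ separate the boundary points. In particular, the topological space $\overline X^\FF$ depends neither on $p$ nor on the $c_i$. If $X=\Gamma$ is a group and $\FF$ consists of the translates $f(\gamma\,\cdot)$, $\gamma\in\Gamma$, of one function, we write $\partial_f\Gamma$ for $\partial_\FF X$.

\subsection{Random walks and the Poisson boundary}
Let $Z=(Z_n)_{n\geq0}$ be an irreducible Markov chain on $X$ with transition matrix $P$. We write $\PP_x$ and $\EE_x$ if it starts in $x$. A function $h$ is {\em harmonic} if $Ph=h$. Unless another chain is specified we use the {\em random walk} on $G$, given by $P(x,y)=b(x,y)/\deg(x)$.

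Two known facts on the random walk will be used. If it is recurrent, then all harmonic functions of finite energy are constant, see \cite{KLW}. If it is transient and $f\in\DD(G)$, then $f(Z_n)$ converges almost surely and in $L^2(\PP_x)$ by a theorem of Ancona, Lyons and Peres \cite{ALP}. Hence, for $\FF\subseteq\DD(G)$ a transient random walk converges to $\partial_\FF X$.

Suppose that the chain converges almost surely to a point $Z_\infty\in\partial_\FF X$, and let $\nu_x$ be the law of $Z_\infty$ under $\PP_x$. We write $f(Z_\infty)$ for $\lim_n f(Z_n)$ whenever this limit exists, also if $f\notin\FF$.

\begin{definition}[Poisson boundary]
We say that $\partial_\FF X$ {\em is the Poisson boundary} of the chain if every bounded harmonic function has the form
$$h(x)=\int_{\partial_\FF X}\varphi\,d\nu_x$$
with a bounded Borel function $\varphi$. A graph has an {\em intrinsic Poisson boundary} if its random walk is transient and this holds for some countable family $\FF$ of bounded functions in $\DD(G)$.
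\end{definition}

Let $H(x,z)$ be the probability that the chain started in $x$ visits $z$. For non-negative harmonic $h$ we have {\em Harnack's inequality}
\begin{equation}\label{eq:harnack}
h(x)\geq H(x,z)h(z),\quad\text{and in particular}\quad\nu_x\geq H(x,z)\nu_z.
\end{equation}
A Borel set $A$ of trajectories is {\em invariant} if membership in $A$ is not affected by deleting the first vertex. Then $h_A(x):=\PP_x(A)$ is harmonic. By martingale convergence, almost surely
\begin{equation}\label{eq:levy}
h_A(Z_n)\to1_A(Z)\quad\text{and}\quad\nu_{Z_n}\to\delta_{Z_\infty}\text{ weakly}.
\end{equation}

\begin{lemma}[Invariant events]\label{lem:basic}
Suppose that the chain converges almost surely to $\partial_\FF X$ and let $o\in X$.
\begin{enumerate}[(a)]
\item Let $\inf_jH(x_j,z_j)>0$. If $A$ is invariant and $h_A(x_j)\to t\in\{0,1\}$, then $h_A(z_j)\to t$. If $\nu_{x_j}\to\delta_\xi$, then $\nu_{z_j}\to\delta_\xi$.
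\item If the indicator of each invariant event is $\PP_o$-almost surely a Borel function of $Z_\infty$, then $\partial_\FF X$ is the Poisson boundary.
\end{enumerate}
\end{lemma}
\begin{proof}
(a): Apply \eqref{eq:harnack} to $h_A$, to $1-h_A$ and to the complement of a neighborhood of $\xi$.

(b): For bounded harmonic $h$ the variable $\limsup_nh(Z_n)$ is invariant. Hence $h(Z_n)\to\varphi(Z_\infty)$ holds $\PP_o$-almost surely for some bounded Borel function $\varphi$. The exceptional event is invariant, so by \eqref{eq:harnack} it is null for every $\PP_x$. Taking expectations gives the claim.
\end{proof}

\begin{lemma}[Approximation]\label{lem:approx}
Let $G$ have an intrinsic Poisson boundary. Then each bounded harmonic function $h$ is the pointwise limit of harmonic functions $h_n\in\DD(G)$ with $\aV{h_n}_\infty\leq\aV{h}_\infty$.
\end{lemma}
\begin{proof}
Let $f\in\DD(G)$ and $u=f-Pf$. Jensen's inequality gives $u\in\ell^2(X,\deg)$. With the norm of this space we have $Q(u)\leq2\aV{u}^2$, and Green's formula reads $Q(f,u)=\aV{u}^2$. Thus
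$$Q(Pf)=Q(f)-2\aV{u}^2+Q(u)\leq Q(f).$$
Now let $\varphi$ represent $h$. Since $h(Z_n)\to\varphi(Z_\infty)$, we can assume $|\varphi|\leq\aV{h}_\infty$. Choose $\sigma$-Lipschitz functions $\varphi_n$ on $\overline X^\FF$ with the same bound that converge to $\varphi$ in $L^1(\nu_o)$. They have finite energy because $\sigma$ is intrinsic with respect to a finite measure. By Fatou's lemma the harmonic functions
$$h_n(x):=\int\varphi_n\,d\nu_x=\lim_{k\to\infty}P^k\varphi_n(x)$$
satisfy $Q(h_n)\leq Q(\varphi_n)$. They converge pointwise to $h$ by \eqref{eq:harnack}.
\end{proof}

\section{Two-sided paths and homogeneous graphs}\label{sec:homogeneous}
In this section we prove the dichotomy in the presence of symmetry. The graphs need not be locally finite. The main step is to make sense of a two-sided random walk with prescribed endpoints and no prescribed starting vertex.

Let $G$ be transient and let $\FF$ be a countable family of bounded functions in $\DD(G)$. We extend $\PP_x$ to two-sided paths $(Z_n)_{n\in\Z}$ by letting $(Z_{-n})_{n\geq0}$ be an independent random walk started in $x$. These measures are carried by the standard Borel space $\Omega$ of paths that converge to $\partial_\FF X$ in both directions. We put
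$$\pi(Z):=(Z_{-\infty},Z_\infty),\qquad M:=\sum_{x\in X}\deg(x)\PP_x.$$
By the symmetry of $b$ the measure $M$ is invariant under the time shift $S$.

Enumerate $X$ and let $\Omega_0$ consist of the paths for which $0$ is the time of the first visit to the visited vertex of smallest index. For each $Z\in\Omega$ there is exactly one $k\in\Z$ with $S^kZ\in\Omega_0$. Hence the restriction $\Theta$ of $M$ to $\Omega_0$ satisfies
\begin{equation}\label{eq:unfold}
\int\sum_{k\in\Z}\Phi\circ S^k\,d\Theta=\int\Phi\,dM\qquad\text{for all Borel }\Phi\geq0.
\end{equation}
This has two consequences for a shift invariant set $E$. It is $\Theta$-null if and only if it is $M$-null. Moreover, $\Theta(E)=M(E\cap\Omega_0')$ for every Borel fundamental domain $\Omega_0'$ of the shift, so $\Theta(E)$ does not depend on the enumeration.

\begin{lemma}[Energy controls the endpoints]\label{lem:douglas}
For all $f\in\DD(G)$ we have
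$$\int|f(Z_\infty)-f(Z_{-\infty})|^2\,d\Theta\leq2Q(f).$$
\end{lemma}
\begin{proof}
Let $K\subseteq X$ be finite. Put $g(x,y)=\sum_{n\geq0}P^n(x,y)/\deg(y)$ and
$$w(x)=1_K(x)\deg(x)\,\PP_x(Z_n\notin K\text{ for all }n\geq1).$$
Decomposing at the last visit to $K$ shows that $\sum_yg(x,y)w(y)$ is the probability to visit $K$ from $x$, and so it is at most $1$. Together with \eqref{eq:unfold}, the same decomposition shows that the paths whose first vertex in $K$ is $x$ and whose last vertex in $K$ is $y$ have $\Theta$-measure $w(x)g(x,y)w(y)$.

Let $\Lambda\supseteq K$ be finite and define $g_\Lambda$ like $g$ for the walk killed outside $\Lambda$. This kernel is symmetric, and $Q(u,g_\Lambda v)=\langle u,v\rangle:=\sum_xu(x)v(x)$ for $u,v$ supported in $\Lambda$. Let $\psi=g_\Lambda w$, so that $0\leq\psi\leq1$. Expanding $Q(g_\Lambda(wf)-f\psi)\geq0$ gives
$$\langle wf,g_\Lambda(wf)\rangle\geq2\langle w,f^2\psi\rangle-Q(f\psi).$$
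Since $\langle w,f^2\psi\rangle=Q(f^2\psi,\psi)$, we obtain
\begin{align*}
&\sum_{x,y}w(x)g_\Lambda(x,y)w(y)(f(x)-f(y))^2\\
&\qquad=2\langle w,f^2\psi\rangle-2\langle wf,g_\Lambda(wf)\rangle\leq2Q(f\psi)-2Q(f^2\psi,\psi)\\
&\qquad=\sum_{x,y}b(x,y)\psi(x)\psi(y)(f(x)-f(y))^2\leq2Q(f).
\end{align*}
Now let $\Lambda\uparrow X$ using monotone convergence, and then $K\uparrow X$ using Fatou's lemma.
\end{proof}

\begin{remark}
Up to time shifts, $\Theta$ is the intensity measure of random interlacements, see \cite{Tei}. The lemma is one half of the classical Douglas formula, see \cite{Doob} for its general form in the continuum. We included a proof in order to avoid assumptions on the graph.
\end{remark}

Let $D$ be the set of pairs of distinct points in $\partial_\FF X$ and let $\theta$ be the restriction of $\pi_*\Theta$ to $D$. The countably many sets
\begin{equation}\label{eq:cover}
\{(\eta,\xi)\mid|f(\eta)-f(\xi)|>1/n\},\qquad f\in\FF,\ n\geq1,
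\end{equation}
cover $D$, and by the lemma they have finite measure. Hence $\theta$ is $\sigma$-finite. This is the decisive use of finite energy. It allows us to disintegrate
$$\Theta|_{\pi^{-1}(D)}=\int_D\Theta_y\,d\theta(y)$$
into {\em probability} measures $\Theta_y$, which for $\theta$-almost all $y$ are carried by $\pi^{-1}(y)$. For $R\geq1$, $x\in X$ and $y\in D$ we let
$$q_R(x,y):=\Theta_y\big(H(x,Z_n)<1/R\text{ for all }n\in\Z\big),$$
and we put $q_R(x,y)=0$ if $y\notin D$. This is the probability that a path with endpoints $y$ stays away from $x$. As $H>0$, it decreases to $0$ when $R\to\infty$. Preimages of $\theta$-null subsets of $D$ are $M$-null, so $q_R(x,\pi(Z))$ is well defined $M$-almost everywhere.

\begin{proposition}[Tightness criterion]\label{prop:tight}
Let $o\in X$. Suppose that $\nu_o$ is not a point mass and that
$$\lim_{R\to\infty}\liminf_{k\to\infty}\EE_o\,q_R(Z_k,\pi(Z))=0.$$
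Then $\partial_\FF X$ is the Poisson boundary.
\end{proposition}
\begin{proof}
Let $A$ be an invariant event. We view it as a shift invariant subset of $\Omega$ that depends only on the future. Call a path {\em regular} if it satisfies \eqref{eq:levy} and also $\nu_{Z_{-n}}\to\delta_{Z_{-\infty}}$. Then $M$-almost every path is regular. By the disintegration and Fatou's lemma, $\PP_o$-almost every $Z$ with $y=(\eta,\xi):=\pi(Z)\in D$ has the following properties:
\begin{itemize}
\item $Z$ is regular,
\item $\Theta_y$-almost every path $Z'$ is regular and satisfies $\pi(Z')=y$,
\item $\inf_R\liminf_kq_R(Z_k,y)=0$.
\end{itemize}
Fix such a $Z$ and let $\varepsilon>0$. Choose $R$ such that $q_R(Z_k,y)<\varepsilon$ for infinitely many $k\geq0$. By Fatou's lemma, with $\Theta_y$-probability at least $1-\varepsilon$ the path $Z'$ admits times $k_j\to\infty$ and $l_j\in\Z$ with
$$H(Z_{k_j},Z'_{l_j})\geq1/R.$$
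Lemma~\ref{lem:basic}~(a) then gives $\nu_{Z'_{l_j}}\to\delta_\xi$ and $h_A(Z'_{l_j})\to1_A(Z)$. No subsequence of $(l_j)$ is constant, since by \eqref{eq:harnack} no $\nu_x$ is a point mass. No subsequence tends to $-\infty$, since $Z'$ is regular and $\eta\neq\xi$. Hence $l_j\to\infty$, and regularity yields $1_A(Z')=1_A(Z)$. As $\varepsilon$ was arbitrary, we have shown
$$1_A(Z)=\Theta_{\pi(Z)}(A)\qquad\PP_o\text{-almost surely on }\{Z_{-\infty}\neq Z_\infty\}.$$
The past is independent of the future. Integrating it out we find
$$1_A(Z)\big(1-\nu_o(\{Z_\infty\})\big)=\int_{\eta\neq Z_\infty}\Theta_{(\eta,Z_\infty)}(A)\,d\nu_o(\eta)$$
almost surely. The second factor on the left is positive. Thus $1_A(Z)$ is a Borel function of $Z_\infty$ and Lemma~\ref{lem:basic}~(b) applies.
\end{proof}

Symmetry makes the tightness condition automatic. To see this, fix $k$ and $R$ and define
$$T(x,z):=\int1_{\{Z_0=x,\,Z_k=z\}}\,q_R(z,\pi(Z))\,dM.$$
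Since $M$ and $\pi$ are shift invariant, we have
\begin{equation}\label{eq:transport}
\begin{split}
\sum_{z\in X}T(o,z)&=\deg(o)\,\EE_o\,q_R(Z_k,\pi(Z)),\\
\sum_{x\in X}T(x,o)&=\deg(o)\,\EE_o\,q_R(o,\pi(Z)).
\end{split}
\end{equation}
Up to null sets, $q_R$ is determined by the values of $\Theta$ on shift invariant sets. Hence $T$ is preserved by every isomorphism of graphs that respects the family $\FF$.

\begin{theorem}[One function suffices]\label{thm:cayley}
Let $G$ be a transient weighted Cayley graph of a countable group $\Gamma$. Let $f\in\DD(G)$ be bounded and suppose that $f(Z_\infty)$ is not almost surely constant. Then $\partial_f\Gamma$ is the Poisson boundary.
\end{theorem}
\begin{proof}
Let $o$ be the identity. We have $T(o,z)=T(z^{-1},o)$, so the two sums in \eqref{eq:transport} agree. The second one does not depend on $k$ and tends to $0$ as $R\to\infty$ by dominated convergence. Since $\nu_o$ is not a point mass, Proposition~\ref{prop:tight} gives the claim.
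\end{proof}

For random graphs we need a canonical family of functions. For $x\neq z$ let $v_{x,z}$ be the unique minimizer of $Q$ among the functions with value $1$ at $x$ and value $0$ at $z$. Truncation shows $0\leq v_{x,z}\leq1$. We denote the family of all these functions by $\FF_G$.

\begin{lemma}[The canonical family]\label{lem:canonical}
If $G$ has a non-constant harmonic function of finite energy, then $G$ is transient and the measure $\nu_o$ on $\partial_{\FF_G}X$ is not a point mass.
\end{lemma}
\begin{proof}
Transience was recalled above. Minimality gives
$$Q(v_{x,z},f)=Q(v_{x,z})(f(x)-f(z)),\qquad f\in\DD(G).$$
So the span of $\FF_G$ is dense in $\DD(G)$ modulo constants. Suppose that $\nu_o$ is a point mass. Then all $\nu_x$ equal $\nu_o$, and $f(Z_\infty)=f(Z_{-\infty})$ holds $M$-almost everywhere for $f\in\FF_G$. By Lemma~\ref{lem:douglas} this extends to all $f\in\DD(G)$. The two limits are independent under $\PP_o$, so $f(Z_\infty)$ is almost surely constant. By \eqref{eq:harnack} the constant does not depend on the starting point. If $f$ is harmonic, then $L^2$-convergence gives $f(x)=\EE_xf(Z_\infty)$, and so $f$ is constant.
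\end{proof}

A random graph $G$ on a fixed set $X$ with a root $o$ is {\em unimodular} if
$$\mathbf E\sum_{z\in X}\tau(G,o,z)=\mathbf E\sum_{x\in X}\tau(G,x,o)$$
for all Borel functions $\tau\geq0$ that are invariant under isomorphisms, compare \cite{AL}. Here $\mathbf E$ is the expectation with respect to $(G,o)$. Weighted Cayley graphs and locally finite transitive graphs with unimodular automorphism group are deterministic examples.

\begin{theorem}[Dichotomy for homogeneous graphs]\label{thm:unimodular}
Let $(G,o)$ be a unimodular random graph with $\mathbf E\deg(o)<\infty$, for instance a weighted Cayley graph. Then almost surely one of the following holds.
\begin{enumerate}[(i)]
\item All harmonic functions of finite energy are constant.
\item $G$ has an intrinsic Poisson boundary. In particular, every bounded harmonic function is a pointwise limit of uniformly bounded harmonic functions of finite energy.
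\end{enumerate}
\end{theorem}
\begin{proof}
We use $\FF=\FF_G$ if $G$ is transient, and we put $q_R=0$ and $T=0$ otherwise. Then $T$ is invariant under isomorphisms.

It is also a Borel function of $b$. Indeed, $v_{x,z}$ is a pointwise limit of minimizers on finite subgraphs, and these functions embed $\partial_\FF X$ into a cube that does not depend on $b$. The function $q_R(z,\cdot)$ is a Radon-Nikodym derivative of two measures on pairs of points in this cube. Both measures depend measurably on $b$ and are finite on the sets \eqref{eq:cover}. Such derivatives have jointly measurable versions, see \cite[Chapter~1]{Kal}.

Unimodularity, \eqref{eq:transport} and Fatou's lemma now yield
$$\mathbf E\Big[\deg(o)\liminf_{k\to\infty}\EE_o\,q_R(Z_k,\pi(Z))\Big]\leq\mathbf E\big[\deg(o)\,\EE_o\,q_R(o,\pi(Z))\big].$$
The right side tends to $0$ as $R\to\infty$, and the integrand on the left is decreasing in $R$. So the limit condition of Proposition~\ref{prop:tight} holds almost surely. If (i) fails, then Lemma~\ref{lem:canonical} supplies the remaining assumption. The last assertion is Lemma~\ref{lem:approx}.
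\end{proof}

\begin{remark}
\begin{enumerate}[(a)]
\item Walks of infinite entropy do occur in Theorem~\ref{thm:cayley}. Let $\Gamma=\Gamma_1*\Gamma_2$ with $\Gamma_1$ infinite and $\Gamma_2$ non-trivial, and let $f$ be the indicator of the reduced words that begin in $\Gamma_1$. If $\gamma$ has $\ell(\gamma)$ syllables, then $f(x)\neq f(x\gamma)$ for at most $\ell(\gamma)+1$ elements $x$. So $Q(f)<\infty$ as soon as $\sum_\gamma b(o,\gamma)\ell(\gamma)<\infty$, which does not restrict the entropy. Non-amenability gives $f-\lim_nP^nf=\sum_nP^n(f-Pf)\in\ell^2(\Gamma)$, and hence $f(Z_\infty)$ is not constant.
\item Some homogeneity is necessary. The Cayley graph of a product of two non-abelian free groups has non-constant bounded harmonic functions but none of finite energy. Joining it to a $3$-regular tree by one edge gives a graph for which both (i) and (ii) fail. We do not settle the case of non-unimodular transitive graphs.
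\item Stationarity was used to identify the Poisson boundary of unimodular planar triangulations in \cite{AHNR}, and criteria that compare a walk with a second path having the same limit appear in \cite{AHNR,HP}. There planarity forces the paths to meet. Here this is the role of Lemma~\ref{lem:douglas}.
\end{enumerate}
\end{remark}

\section{Walls and the Poisson boundary}\label{sec:walls}
A rough isometry destroys the stationarity on which the previous section relies. In this section we replace it by counting. Throughout, $G$ has bounded local geometry and $|\nabla f|(x):=\max_{y\sim x}|f(x)-f(y)|$.

\begin{definition}[Wall system]
A {\em wall system} of exponent $p$ is a family of functions $f_v\colon X\to[0,1]$, $v\in X$, with the following properties.
\begin{enumerate}
\item[(W1)] As $R\to\infty$,
$$\sup_{v}\sum_{x:\,d(v,x)\geq R}|\nabla f_v|(x)^p+\sup_{x}\sum_{v:\,d(v,x)\geq R}|\nabla f_v|(x)^p\to0.$$
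\item[(W2)] For each $R$ there is $R'$ such that every $f_v$ takes both values $0$ and $1$ on $\{x\mid R\leq d(v,x)\leq R'\}$.
\end{enumerate}
\end{definition}

The model case is a regular tree, with $f_v$ the indicator of one branch at $v$. In general, $f_v$ may also pass slowly from $0$ to $1$ far away from $v$. We will show that the walk rarely takes such a route. Reversibility plays no role in this, and we work with essentially the class of chains introduced by Goldsborough and Sisto \cite{GS}.

\begin{definition}[Tame chain]
A Markov chain on $X$ is {\em tame} if there are an integer $L\geq1$ and $0<\rho<1$ such that $P(x,y)=0$ for $d(x,y)>L$, $H(x,y)\geq1/L$ for $x\sim y$, and $P^n(x,y)\leq L\rho^n$ for all $x,y$ and $n$.
\end{definition}

The random walk on a non-amenable graph of bounded local geometry is tame, since its spectral radius is less than one \cite[Section~10]{Woe}.

For the rest of this section we fix a wall system and a tame chain. Condition (W1) and membership in $\DD^p(G)$ are preserved when $p$ increases, so we assume that $p$ is an integer. The letter $C$ denotes constants that depend only on the graph, the wall system and the chain. With $\lambda:=\rho^{1/p}$, Jensen's inequality gives
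\begin{equation}\label{eq:decay}
P^nu(x)\leq(P^nu^p(x))^{1/p}\leq L\lambda^n\aV{u}_p\qquad\text{for }u\geq0.
\end{equation}
One step of the chain from $x$ changes a function $f$ by at most
$$a_f(x):=\max_{y\in B_L(x)}|f(x)-f(y)|\leq\sum_{z\in B_L(x)}|\nabla f|(z).$$
We abbreviate $a_v:=a_{f_v}$ and put $a_v^R(x):=a_v(x)1_{\{d(v,x)\geq R\}}$. Let $\varepsilon(R)$ be the supremum of the $\ell^p$-norms of all rows and columns of the matrix $(a_v^R(x))_{v,x}$. By (W1) and bounded valence, $\varepsilon(0)<\infty$ and $\varepsilon(R)$ decreases to $0$.

\begin{lemma}[Convergence]\label{lem:conv}
For $f\in\DD^p(G)$ the limit $f(Z_\infty)$ exists almost surely, and for all $x\in X$ and $n\geq0$
\begin{align}
\EE_x|f(Z_\infty)-f(Z_n)|&\leq C\lambda^n\aV{a_f}_p,\label{eq:tail}\\
\EE_x|f(Z_\infty)-f(x)|&\leq n\max_{B_{Ln}(x)}a_f+C\lambda^n\aV{a_f}_p.\label{eq:start}
\end{align}
If $\FF$ is a countable family of bounded functions in $\DD^p(G)$, then the chain converges almost surely to $\partial_\FF X$, and $\nu_x\to\delta_\xi$ as $x\to\xi\in\partial_\FF X$.
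\end{lemma}
\begin{proof}
We have $a_f\in\ell^p(X)$, and \eqref{eq:decay} gives $\EE_x\sum_{k\geq n}a_f(Z_k)\leq C\lambda^n\aV{a_f}_p$. This proves the existence of the limit and both estimates. Tame chains are transient, so the chain converges to $\partial_\FF X$. Since $a_f$ vanishes at infinity, the left side of \eqref{eq:start} tends to $0$ as $x\to\xi$. Applying this to all $f\in\FF$ gives $\nu_x\to\delta_\xi$.
\end{proof}

The next estimate is the main tool. Its proof uses the expansion over ordered times that is familiar from Kac's moment formula. What matters is that the bound is linear in $n$.

\begin{lemma}[Moment estimate]\label{lem:moment}
Let $\kappa\colon X\times X\to[0,\infty)$ be a matrix whose rows and columns have $\ell^p$-norm at most $K$. Then for all $o\in X$ and $n\geq1$
$$\sum_{i\in X}\EE_o\Big(\sum_{l=0}^{n-1}\kappa(i,Z_l)\Big)^{p+1}\leq CK^{p+1}n.$$
\end{lemma}
\begin{proof}
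We can assume $K=1$, so that $\kappa\leq1$. Let $\GG_l$ be the $\sigma$-algebra generated by $Z_0,\ldots,Z_l$. Fix times $0\leq l_0\leq\dots\leq l_p<n$ and put
$$\beta_i:=\EE_o\Big[\prod_{j=1}^p\kappa(i,Z_{l_j})\,\Big|\,\GG_{l_0}\Big].$$
H\"older's inequality and the bound on the columns give $\sum_i\beta_i\leq1$. Keeping only the last factor and using \eqref{eq:decay} with the bound on the rows gives $\beta_i\leq L\lambda^{l_p-l_0}$. Hence
$$\sum_i\kappa(i,Z_{l_0})\beta_i\leq\Big(\sum_i\kappa(i,Z_{l_0})^p\beta_i\Big)^{1/p}\leq\big(L\lambda^{l_p-l_0}\big)^{1/p}.$$
At most $n(s+1)^{p-1}$ choices of times satisfy $l_p-l_0=s$. After expanding the power, the sum in the statement is therefore at most
\[(p+1)!\,n\sum_{s\geq0}(s+1)^{p-1}(L\lambda^s)^{1/p}\leq Cn.\qedhere\]
\end{proof}

For a trajectory $Z$ starting in $o$ we consider the set
$$W:=\{v\in X\mid|f_v(Z_\infty)-f_v(o)|\geq1/8\}$$
of walls that separate $o$ from the limit. It depends on $Z$ only through the limits $f_v(Z_\infty)$. We put $W_n:=W\cap B_{Ln}(o)$. The following two lemmas say that $W$ is large and that most of it lies close to $Z$.

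\begin{lemma}[Many walls are crossed]\label{lem:many}
There is $\delta>0$ such that the following holds for all $o\in X$.
\begin{enumerate}[(a)]
\item For every set $I$ of $m\geq1$ consecutive times,
$$\PP_o\big(\#\{k\in I\mid Z_k\in W\}<\delta m\big)\leq C/m.$$
\item For all $c>0$ and $n\geq1$ we have $\PP_o(\#W_n<cn)\leq C(c+1/n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a): By \eqref{eq:start} and $a_v(x)\leq\varepsilon(d(v,x))$ there is $R$ with
$$\EE_x|f_v(Z_\infty)-f_v(x)|\leq1/8\quad\text{whenever }d(v,x)\geq R.$$
Choose $R'$ as in (W2). For each $v$ there is $x$ with $R\leq d(v,x)\leq R'$ and $|f_v(x)-f_v(o)|\geq1/2$. The chain started in $v$ visits $x$ with probability at least $L^{-R'}$. The strong Markov property and Markov's inequality give
\begin{equation}\label{eq:cross}
\PP_v\big(|f_v(Z_\infty)-f_v(o)|\geq1/4\big)\geq L^{-R'}/2=:2\delta.
\end{equation}
Let $\chi(s)=\min\{(8s-1)_+,1\}$ and put
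$$\psi_k:=\chi\big(|f_{Z_k}(Z_\infty)-f_{Z_k}(o)|\big),\qquad\Delta_k:=\psi_k-\EE_o[\psi_k\mid\GG_k].$$
Then $\psi_k\leq1_W(Z_k)$, and $\EE_o[\psi_k\mid\GG_k]\geq2\delta$ by \eqref{eq:cross}. For $l\geq k$ let $\psi_{k,l}$ arise from $\psi_k$ by replacing $Z_\infty$ with $Z_l$. This variable is $\GG_l$-measurable, while $\EE_o[\Delta_l\mid\GG_l]=0$ and $|\Delta_l|\leq1$. Using \eqref{eq:tail} and the Markov property at time $k$ we get
$$|\EE_o\Delta_k\Delta_l|=|\EE_o(\psi_k-\psi_{k,l})\Delta_l|\leq C\lambda^{l-k}.$$
Thus $\EE_o(\sum_{k\in I}\Delta_k)^2\leq Cm$, and Chebyshev's inequality proves (a).

(b): Let $N$ be the number of pairs $(k,l)$ with $0\leq k,l<n$ and $Z_k=Z_l$. Tameness gives $\EE_oN\leq Cn$. Since $Z_k\in B_{Ln}(o)$ for $k<n$, the Cauchy-Schwarz inequality yields
$$\big(\#\{k<n\mid Z_k\in W\}\big)^2\leq N\cdot\#W_n.$$
By (a) we obtain $\PP_o(\#W_n<cn)\leq C/n+\PP_o(N\geq\delta^2n/c)\leq C/n+Cc$.
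\end{proof}

\begin{lemma}[Few walls are crossed at a distance]\label{lem:few}
Let $W_{n,R}(Z)$ be the set of all $v\in W_n$ with $d(v,Z_k)\geq R$ for every $k\geq0$. Then
$$\EE_o\,\#W_{n,R}(Z)\leq C\varepsilon(R)^{p+1}n+C.$$
\end{lemma}
\begin{proof}
Balls grow at most exponentially, so there is an integer $J$ with $\lambda^{Jn}\#B_{Ln}(o)\leq1$ for all $o$ and $n$. Each $v\in W_{n,R}(Z)$ satisfies
$$\sum_{k<Jn}a_v^R(Z_k)\geq\frac1{16}\qquad\text{or}\qquad|f_v(Z_\infty)-f_v(Z_{Jn})|\geq\frac1{16}.$$
By Lemma~\ref{lem:moment} with $\kappa(v,x)=a_v^R(x)$, the expected number of $v\in X$ with the first property is at most $C\varepsilon(R)^{p+1}n$. By \eqref{eq:tail} and the choice of $J$, the expected number of $v\in B_{Ln}(o)$ with the second property is at most $C$.
\end{proof}

\begin{theorem}[Walls determine the Poisson boundary]\label{thm:walls}
Let $G$ have bounded local geometry and a wall system $(f_v)$ of exponent $p$. Let $\FF$ be a countable family of bounded functions in $\DD^p(G)$ such that all $f_v$ extend continuously to $\overline X^\FF$. Then $\partial_\FF X$ is the Poisson boundary of every tame chain on $G$. Moreover, every continuous function on $\partial_\FF X$ has a continuous extension to $\overline X^\FF$ that is harmonic on $X$.
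\end{theorem}
\begin{proof}
Convergence of the chain and the last assertion follow from Lemma~\ref{lem:conv}. Let $Z$ and $Z'$ be two trajectories with law $\PP_o$ that have the same limit in $\partial_\FF X$ and are conditionally independent given this limit. They define the same set $W$. Let $V_R$ be the set of vertices that lie within distance $R$ of both trajectories. Then
$$\#V_R\geq\#W_n-\#W_{n,R}(Z)-\#W_{n,R}(Z').$$
Let $\alpha>0$. By Lemma~\ref{lem:many}~(b) there is $c>0$ with $\PP_o(\#W_n<cn)\leq\alpha$ for all large $n$. By Lemma~\ref{lem:few} there is $R$ with $\PP_o(\#W_{n,R}(Z)\geq cn/3)\leq\alpha$ for all large $n$. For these $n$ we have $\#V_R\geq cn/3$ with probability at least $1-3\alpha$. Letting $n\to\infty$ and then $\alpha\to0$ shows that almost surely some $V_R$ is infinite.

Balls are finite, so almost surely there are $R$ and times $k_j,l_j\to\infty$ with $d(Z_{k_j},Z'_{l_j})\leq2R$. In particular, $H(Z_{k_j},Z'_{l_j})\geq L^{-2R}$. For an invariant event $A$, Lemma~\ref{lem:basic}~(a) and \eqref{eq:levy} now give $1_A(Z)=1_A(Z')$ almost surely. By conditional independence, $t:=\PP_o(A\mid Z_\infty)$ satisfies $\EE_o[t(1-t)]=0$. Hence $1_A(Z)=t$ almost surely, and Lemma~\ref{lem:basic}~(b) finishes the proof.
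\end{proof}

\begin{remark}
The set $W$ is analogous to the rays and strips of \cite{Kai}. For invariant walks entropy theory makes subexponential growth of such sets sufficient. Without invariance this theory is not available, which is why we need the matching linear bounds in Lemmas~\ref{lem:many} and~\ref{lem:few}.
\end{remark}

\section{Groups and rough isometries}\label{sec:rough}
In this section we construct wall systems from one function on a group and transport them along rough isometries.

Let $\Gamma$ be an infinite finitely generated group. We identify it with one of its Cayley graphs and write $|\gamma|$ for the word length. Its {\em first $\ell^p$-cohomology} is
$$\ell^pH^1(\Gamma):=\DD^p(\Gamma)/(\ell^p(\Gamma)\oplus\R).$$
We call $f\in\DD^p(\Gamma)$ {\em separating} if $0\leq f\leq1$ and $f$ takes each of the values $0$ and $1$ infinitely often.

\begin{lemma}[From cohomology to walls]\label{lem:groupwalls}
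\begin{enumerate}[(a)]
\item If $\Gamma$ is non-amenable and $\ell^pH^1(\Gamma)\neq0$, then there is a separating $f\in\DD^p(\Gamma)$.
\item Let $f\in\DD^p(\Gamma)$ be separating, let $G$ have bounded local geometry and let $\phi\colon X\to\Gamma$ be a rough isometry. Then
$$f_v(x):=\min\big\{\big(3f(\phi(v)^{-1}\phi(x))-1\big)_+,1\big\}$$
defines a wall system of exponent $p$ on $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a): Let $u\in\DD^p(\Gamma)$ represent a non-trivial class. Suppose that $u$ has a finite limit $c$ at infinity. Applying \eqref{eq:sobolev} to $(|u-c|-s)_+$ and letting $s\downarrow0$ gives $u-c\in\ell^p(\Gamma)$, a contradiction. If $|u|\to\infty$, then the finitely supported functions $(s-|u|)_+$ violate \eqref{eq:sobolev} for large $s$. Hence there are $s<t$ such that $\{u\leq s\}$ and $\{u\geq t\}$ are both infinite. Take $f=\min\{(u-s)_+/(t-s),1\}$.

(b): Choose $r$ such that $\phi$ maps neighbors to points at distance at most $r$, has fibers of size at most $r$ and has $r$-dense image. The function $u(\gamma):=\max_{|s|\leq r}|f(\gamma)-f(\gamma s)|$ belongs to $\ell^p(\Gamma)$, and
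$$|\nabla f_v|(x)\leq3u(\phi(v)^{-1}\phi(x)).$$
If one of $v,x$ is fixed, then each $\gamma$ occurs at most $r$ times as $\phi(v)^{-1}\phi(x)$. Moreover, $|\phi(v)^{-1}\phi(x)|\to\infty$ uniformly as $d(v,x)\to\infty$. This proves (W1).

For (W2) choose $\gamma_0,\gamma_1$ of large word length with $f(\gamma_i)=i$ and $u(\gamma_i)\leq1/3$. Given $v$, pick $x_i$ such that $\phi(x_i)$ is within distance $r$ of $\phi(v)\gamma_i$. Then $f_v(x_i)=i$. The distance $d(v,x_i)$ is bounded independently of $v$, and it exceeds a given $R$ if the $|\gamma_i|$ were chosen large enough.
\end{proof}

\begin{theorem}[One boundary for the rough isometry class]\label{thm:rough}
Let $\Gamma$ be a finitely generated non-amenable group with $\ell^pH^1(\Gamma)\neq0$ for some $1<p<\infty$, and let $f\in\DD^p(\Gamma)$ be any separating function. Let $G$ be a graph of bounded local geometry and let $\phi\colon X\to\Gamma$ be a rough isometry. Then the following holds for the random walk on $G$ and, more generally, for every tame chain on $G$.
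\begin{enumerate}[(a)]
\item Almost surely $\phi(Z_n)$ converges to a point $Z_\infty\in\partial_f\Gamma$.
\item The bounded harmonic functions are exactly the functions $h(x)=\EE_x\varphi(Z_\infty)$ with $\varphi$ a bounded Borel function on $\partial_f\Gamma$.
\item If $\varphi$ is continuous, then $h(x)\to\varphi(\xi)$ as $\phi(x)\to\xi\in\partial_f\Gamma$.
\end{enumerate}
\end{theorem}
\begin{proof}
The graph $G$ is non-amenable, so its random walk is tame. Let $\FF$ consist of the functions $f(\gamma\phi(\cdot))$, $\gamma\in\Gamma$. With $u$ as in the proof of Lemma~\ref{lem:groupwalls}~(b), their gradients are bounded by $u(\gamma\phi(\cdot))$. Hence $\FF\subseteq\DD^p(G)$. Each wall from that lemma is a continuous function of a member of $\FF$, so Theorem~\ref{thm:walls} applies.

It remains to identify $\partial_\FF X$ with $\partial_f\Gamma$. These spaces consist of the limits in $[0,1]^\Gamma$ of $(f(\gamma x))_{\gamma\in\Gamma}$ as $x$ tends to infinity in $\phi(X)$ and in $\Gamma$, respectively. They coincide because $\phi(X)$ is $r$-dense and $u$ vanishes at infinity.
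\end{proof}

For $p=2$ the assumptions simplify. A Cayley graph of $\Gamma$ has a non-constant harmonic function of finite energy if and only if the first $\ell^2$-Betti number $\beta_1^{(2)}(\Gamma)$ is positive \cite{BV}. In this case $\Gamma$ is non-amenable by the theorem of Cheeger and Gromov \cite{CG}, and $\ell^2H^1(\Gamma)\neq0$ by the maximum principle. Thus Theorem~\ref{thm:rough} covers all finitely generated groups with $\beta_1^{(2)}>0$.

\begin{corollary}[Dichotomy for roughly homogeneous graphs]\label{cor:dichotomy}
Let $G$ have bounded local geometry and be roughly isometric to a Cayley graph. Then all harmonic functions of finite energy on $G$ are constant, or $G$ has an intrinsic Poisson boundary. In the latter case every bounded harmonic function is a pointwise limit of uniformly bounded harmonic functions of finite energy.
\end{corollary}
\begin{proof}
If $G$ has a non-constant harmonic function of finite energy, then so does the Cayley graph by \cite{Soa}. Hence the previous proof applies with $p=2$ and gives a family $\FF\subseteq\DD(G)$ for which $\partial_\FF X$ is the Poisson boundary. Now use Lemma~\ref{lem:approx}.
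\end{proof}

\begin{remark}
\begin{enumerate}[(a)]
\item Only the space $\partial_f\Gamma$ is common to all chains. We do not claim that the hitting measures of different chains are equivalent.
\item Non-elementary hyperbolic groups have $\ell^pH^1\neq0$ for large $p$, see \cite{BP}. For them a boundary that works in the whole rough isometry class is provided by Ancona's theory \cite{Anc}. A result of the same kind for graphs roughly isometric to proper plane graphs is due to Hutchcroft and Peres \cite{HP}.
\item There are finitely generated torsion groups \cite{Osi,LO} and finitely generated simple groups \cite{OT} with $\beta_1^{(2)}>0$. We are not aware of an earlier description of their Poisson boundaries, even for the simple random walk.
\end{enumerate}
\end{remark}

\section{Detours and cut points}
Lemma~\ref{lem:few} says that the chain itself seldom bypasses a wall. In this section we apply the moment estimate to the transposed matrix and show that no short path can bypass the walls along a trajectory. We use the notation of Section~\ref{sec:walls} for the random walk.

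\begin{proposition}[Detours are long]\label{prop:detour}
Let $G$ be a non-amenable graph of bounded local geometry with a wall system. There are $c,C,m_0>0$ such that for all $o\in X$ and all integers $n\geq m\geq m_0$ there exist $y,z\in X$ with the following properties.
\begin{enumerate}[(a)]
\item Both $d(o,z)$ and $d(z,y)$ lie between $cn$ and $2Ln$.
\item If a path from $o$ to $y$ avoids $B_{(L+1)m}(z)$ and has $N$ vertices, then $m\leq C\varepsilon(m)N$.
\end{enumerate}
\end{proposition}
\begin{proof}
Start the random walk in $o$ and put $z=Z_n$, $y=Z_{3n}$, $I=\{n,\ldots,n+m-1\}$ and
$$U(x):=\sum_{k\in I}a^m_{Z_k}(x).$$
We apply Lemma~\ref{lem:moment} from time $n$ on to the matrix $\kappa(x,v)=a_v^m(x)$. With probability at least $1/2$ this gives
\begin{equation}\label{eq:U}
\aV{U}_{p+1}\leq C\varepsilon(m)m^{1/(p+1)}.
\end{equation}
By \eqref{eq:tail}, with probability at least $1-Cn\lambda^n$ we have $|f_{Z_k}(Z_\infty)-f_{Z_k}(y)|\leq1/16$ for all $k\in I$. Together with Lemma~\ref{lem:many}~(a) this shows
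\begin{equation}\label{eq:sum}
\sum_{k\in I}|f_{Z_k}(y)-f_{Z_k}(o)|\geq\delta m/16
\end{equation}
with probability at least $1-C/m-Cn\lambda^n$. Finally, (a) fails with probability at most $2L\rho^n\sup_x\#B_{cn}(x)$, which tends to $0$ if $c$ is small. For large $m_0$ we can therefore fix a trajectory that satisfies (a), \eqref{eq:U} and \eqref{eq:sum}. We can also assume $\varepsilon(m_0)\leq1$.

Let $\zeta$ be a path as in (b). After erasing loops its vertices are distinct. They have distance at least $m$ from each $Z_k$, $k\in I$. Summing the increments of the functions $f_{Z_k}$ along $\zeta$ and using H\"older's inequality we find
$$\frac{\delta m}{16}\leq\sum_{x\in\zeta}U(x)\leq C\varepsilon(m)\,m^{1/(p+1)}N^{p/(p+1)}.$$
Hence $m\leq C\varepsilon(m)^{(p+1)/p}N\leq C\varepsilon(m)N$.
\end{proof}

An {\em asymptotic cone} of $G$ is the ultralimit of the pointed spaces $(X,d/r_j,o_j)$ along a non-principal ultrafilter $\omega$, where $r_j\to\infty$ and $o_j\in X$. It is a geodesic metric space, see \cite{DS}. A {\em cut point} is a point whose complement is disconnected.

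\begin{theorem}[Cut points]\label{thm:cut}
Let $G$ be a non-amenable graph of bounded local geometry with a wall system. Then every asymptotic cone of $G$ has a cut point.
\end{theorem}
\begin{proof}
Let $n_j=\lceil r_j\rceil$ and $m_j=\lceil\sqrt{n_j}+n_j\,\varepsilon(\sqrt{n_j})^{1/2}\rceil$. Since $\varepsilon$ decreases to $0$, we have
$$m_j\to\infty,\qquad m_j/r_j\to0,\qquad r_j\varepsilon(m_j)/m_j\to0.$$
For large $j$ choose $y_j,z_j$ for $o_j,n_j,m_j$ as in the previous proposition. The sequences $(o_j),(y_j),(z_j)$ define points $o,y,z$ of the cone with $z\notin\{o,y\}$.

Suppose that the complement of $z$ is connected. As an open subset of a geodesic space it is then path connected. So there are $s>0$ and finitely many points $o=w^0,\ldots,w^k=y$, $k\geq1$, at distance more than $2s$ from $z$, with consecutive points at distance less than $s$. Represent these points by sequences of vertices, using $(o_j)$ and $(y_j)$ for the endpoints, and join consecutive vertices by geodesics. For $\omega$-almost all $j$ this gives a path from $o_j$ to $y_j$ that has at most $ksr_j+1$ vertices and avoids $B_{sr_j}(z_j)$. For large $j$ this ball contains $B_{(L+1)m_j}(z_j)$. Proposition~\ref{prop:detour} yields $m_j\leq C\varepsilon(m_j)(ksr_j+1)$, contradicting the choice of $m_j$.
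\end{proof}

\begin{corollary}\label{cor:cut}
Let $\Gamma$ be a finitely generated group. If $\beta_1^{(2)}(\Gamma)>0$ or, more generally, if $\Gamma$ is non-amenable and $\ell^pH^1(\Gamma)\neq0$ for some $1<p<\infty$, then every asymptotic cone of $\Gamma$ has a cut point.
\end{corollary}
\begin{proof}
Lemma~\ref{lem:groupwalls}, with $\phi$ the identity, provides a wall system. Now apply Theorem~\ref{thm:cut}.
\end{proof}

\begin{remark}
In the terminology of Dru\c{t}u and Sapir \cite{DS} such groups are constricted. The corollary can also be read as a Liouville theorem. If a single asymptotic cone of a Cayley graph has no cut point, then all harmonic functions of finite energy on this graph are constant.
\end{remark}

\end{document}
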